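\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HH}{{\mathfrak H}}
\newcommand{\oS}{{\overline{S}}}
\newcommand{\oZ}{{\overline{Z}}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title[Satake strata are tautological]{The boundary strata of the
Satake compactification are tautological}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove in characteristic zero the conjecture of Ekedahl and van der
Geer which expresses the boundary strata of the Satake compactification
of $\sA_g$, in the rational Chow group, as products of Chern classes of
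the Hodge bundle. With a level structure, such a formula holds for each
boundary component separately.
\end{abstract}
\maketitle

\section{Introduction}

Let $\sA_g$ be the moduli stack of principally polarized abelian
varieties of dimension $g$ over a field $k$, let $\tilde{\sA}_g$ be a
smooth toroidal compactification, and let
$$q:\tilde{\sA}_g\to A_g^*=A_g\sqcup A_{g-1}\sqcup\cdots\sqcup A_0$$
be the morphism to the Satake compactification. The Hodge bundle $\E$
extends to $\tilde{\sA}_g$, and we denote its Chern classes by
$\lambda_i$. All Chow groups and cohomology groups have rational
coefficients. Van der Geer \cite{vdG} showed that $\lambda_g=0$ and
$c(\E)c(\E^\vee)=1$ in the Chow ring of $\sA_g$. Esnault and Viehweg
\cite{EV} showed that the second relation persists in the Chow ring of
$\tilde{\sA}_g$.

The first one does not. For $g=1$ the discriminant identifies
$12\lambda_1$ with the cusp, and Ekedahl and van der Geer \cite{EG}
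found that for every $g$ the class $q_*\lambda_g$ is $|\zeta(1-2g)|$
times the class of the boundary. They conjectured (\cite{EG}, \S 3) that
each deeper stratum is given in the same way by a product of
$\lambda$-classes. To state the formula, we weight the fundamental class
of the coarse space $A_h^*\subset A_g^*$ by the number of sign changes
on $\mathbb G_m^{g-h}\times B$, for $B$ an abelian variety of dimension
$h$. That is, we set
$$[A_h^*]_\Q=2^{-(g-h+1)}[A_h^*]\ \text{ for } h\ge1,\qquad
[A_0^*]_\Q=2^{-g}[A_0^*].$$

Our main result is the conjectured formula, in this normalization.

\begin{thm}\label{main}
Let $k$ have characteristic zero. For $0\le h<g$ one has
$$q_*(\lambda_{h+1}\lambda_{h+2}\cdots\lambda_g)=
\Big(\prod_{j=h+1}^g|\zeta(1-2j)|\Big)\,[A_h^*]_\Q
\in CH_{h(h+1)/2}(A_g^*).$$
\end{thm}

Ekedahl and van der Geer proved this for $h=g-1$ and $h=g-2$, and for
all $h$ in positive characteristic. The latter case does not imply the
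theorem, since specialization need not be injective on Chow groups.

We obtain a finer statement at level $n\ge3$, where there are many
boundary components of each genus. They all have the same class in the
Chow group, and this class is an explicit multiple of
$q_*(\lambda_{h+1}\cdots\lambda_g)$ (Theorem \ref{level}). We also find
all relations among the $\lambda_i$ on the locus of toric rank at most
$r$. Besides $c(\E)c(\E^\vee)=1$ there is only one, namely
$\lambda_{g-r}\cdots\lambda_g=0$ (Theorem \ref{partial}). For $r=0$ this
is van der Geer's presentation. For $r=1$, see also \cite{BFIM}, where
the tautological ring of the universal family is determined.

The proof in \cite{EG} for $h=g-1$ computes a boundary cycle
representing $\lambda_g$ in toric rank one. We do not continue this
computation into higher rank, and keep track of supports only. The Chern
classes of a semi-abelian scheme over a smooth projective variety depend
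only on the abelian part of its generic fibre (Lemma \ref{generic}).
Hence $\lambda_h$ moves any cycle lying over $A_h^*$ to one lying over
$A_{h-1}^*$, and $\lambda_j$ kills it for $j>h$. The last assertion is
due to Canning, Molcho, Oprea and Pandharipande \cite{CMOP} for $j=g$.
To compare two boundary components, we join them by a family
parametrized by a modular curve and apply the theorem of Manin and
Drinfeld (Proposition \ref{MD}).

To compute the coefficient, we let the $\lambda_i$ operate on the Chow
groups of the Satake compactification itself (Theorem \ref{descent}).
Lifts to its cohomology were constructed by Charney and Lee \cite{CL}
and by Goresky and Pardon \cite{GP}. Looijenga \cite{L} showed that the
latter are in general not rational. In positive characteristic, van der
Geer and Looijenga \cite{GL} obtained lifts from the Ekedahl--Oort
strata.

Until the proof of Theorem \ref{main}, the ground field is $\C$. We
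write $d_h=h(h+1)/2$.

\section{An annihilator in the tautological ring}

Let $R_g$ be the quotient of the graded ring
$\Q[\lambda_1,\ldots,\lambda_g]$, with $\deg\lambda_i=i$, by the
homogeneous components of
$$(1+\lambda_1+\cdots+\lambda_g)
(1-\lambda_1+\cdots+(-1)^g\lambda_g)-1.$$
This is the cohomology ring of the Lagrangian Grassmannian. The $2^g$
square-free monomials form a basis, and the pairing
$$\langle a,b\rangle=\text{coefficient of }
\lambda_1\cdots\lambda_g\text{ in }ab$$
is perfect (\cite{vdG}, \S 1). For $0\le h\le g$ we set
$$I_h=(\lambda_{h+1},\ldots,\lambda_g)\subset R_g,\qquad
\Lambda_h=\lambda_{h+1}\cdots\lambda_g .$$
Thus $I_g=0$, $\Lambda_g=1$, and $\Lambda_h$ has degree $d_g-d_h$.

\begin{lem}\label{ann}
The orthogonal complement of $I_h$ is the ideal $(\Lambda_h)$. It has
dimension $2^h$.
\end{lem}

\begin{proof}
The presentation gives $R_g/I_h=R_h$. For $h\ge1$ the relation of degree
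$2h$ in $R_h$ is $\lambda_h^2=0$, so $\lambda_h^2\in I_h$. Therefore
$$I_{h-1}\Lambda_{h-1}=((\lambda_h)+I_h)\,\lambda_h\Lambda_h
\subset I_h\Lambda_h .$$
Starting from $I_g=0$, we get $I_h\Lambda_h=0$ for all $h$, hence
$(\Lambda_h)\subset I_h^\perp$. The space $I_h^\perp$ has dimension
$\dim R_h=2^h$, and $(\Lambda_h)$ contains $2^h$ square-free monomials.
So the two are equal.
\end{proof}

\section{The geometry of the boundary strata}

In this section we collect what is needed about Siegel modular
varieties, and compare their boundary strata with one another.

Fix $n\ge3$. Let $\Sp_{2g}(\Z,n)$ be the principal congruence subgroup
of level $n$, let $\HH_g$ be the Siegel upper half space, and put
$$S=A_{g,n}=\Sp_{2g}(\Z,n)\backslash\HH_g .$$
This is a smooth connected variety of dimension $d_g$, carrying a
universal abelian scheme. We denote by $S^*=A_{g,n}^*$ its Satake
compactification, and choose a smooth projective toroidal
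compactification $\oS=\overline{A}_{g,n}$. We use the same notation in
every genus, with $A_{0,n}$ a point. Set
\begin{equation}\label{vol}
v_h=|\Sp_{2h}(\Z/n)|\cdot\prod_{j=1}^h\frac{|\zeta(1-2j)|}{2},
\qquad v_0=1 .
\end{equation}

\begin{thm}\label{known}
These varieties have the following properties.
\begin{itemize}
\item[1.] The universal abelian scheme extends to a semi-abelian scheme
$G\to\oS$. We write $\E=(\Lie G)^\vee$ and $\lambda_i=c_i(\E)$.
\item[2.] $S^*$ is projective, and the identity of $S$ extends to a
morphism $q:\oS\to S^*$.
\item[3.] $S^*$ is the disjoint union of finitely many locally closed
strata $Z_U$, indexed by the $\Sp_{2g}(\Z,n)$-orbits of isotropic
subspaces $U\subset\Q^{2g}$. We call $h=g-\dim U$ the genus of $Z_U$.
The set $\oZ_U\setminus Z_U$ is a union of strata of smaller genus.
\item[4.] A stratum $Z$ of genus $h$ is isomorphic to $A_{h,n}$. For a
geometric point $x$ of $q^{-1}(Z)$, the abelian part of $G_x$ is the
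abelian variety parametrized by $q(x)$.
\item[5.] For $g\ge1$ one has $\lambda_g|_S=0$ in $CH^g(S)$.
\item[6.] One has $c(\E)c(\E^\vee)=1$ in $CH^\bullet(\oS)$.
\item[7.] One has $\deg(\lambda_1\cdots\lambda_g)=v_g$ on $\oS$.
\end{itemize}
\end{thm}

\begin{proof}
For 1.--4. we refer to \cite{BB} and to \cite{FC}, IV.6.7, V.2.3, V.2.5
and V.5.8. Statement 5. is in \cite{vdG}, \S 1. Statement 6. is
\cite{EV}, Theorem 1.1, because the Deligne extension of the first
de~Rham cohomology is an extension of $\E^\vee$ by $\E$. Finally, by the
proportionality theorem \cite{Mu} and Siegel's volume formula, the
degree of $\lambda_1\cdots\lambda_g$ on the stack $\tilde{\sA}_g$ is
$\prod_{j=1}^g(|\zeta(1-2j)|/2)$ (see \cite{vdG}, \cite{CMOP}). The map
$S\to\sA_g$ has degree $|\Sp_{2g}(\Z/n)|$, which gives 7.
\end{proof}

By 6. there is a ring homomorphism $R_g\to CH^\bullet(\oS)$, and by 7.
it satisfies
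\begin{equation}\label{pairing}
\deg(ab)=v_g\langle a,b\rangle\quad\text{for }a,b\in R_g .
\end{equation}
In particular it is injective.

\begin{prop}\label{MD}
If $Z$ and $Z'$ are strata of the same genus $h$, then $[\oZ']$ is a
positive rational multiple of $[\oZ]$ in $CH_{d_h}(S^*)$.
\end{prop}

\begin{proof}
We may assume $r=g-h>0$. Write $Z=Z_U$ and $Z'=Z_{U'}$. Call two
isotropic subspaces of dimension $r$ opposite if the symplectic form
pairs them perfectly. Being opposite to a given subspace is a non-empty
open condition on the isotropic Grassmannian, which is irreducible and
has a dense set of rational points. So some rational isotropic subspace
is opposite to both $U$ and $U'$. It therefore suffices to treat the
case where $U$ and $U'$ are opposite.

Choose a basis $e_1,\ldots,e_r$ of $U$, the dual basis
$f_1,\ldots,f_r$ of $U'$, and a symplectic basis of
$(U\oplus U')^\perp$. Together they form a symplectic basis of
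$\Q^{2g}$. Let $\Sp_2$ act in the standard way on each plane
$\langle e_i,f_i\rangle$, and let $\Sp_{2h}$ act on
$(U\oplus U')^\perp$. This defines a homomorphism
$$\iota:\Sp_2\times\Sp_{2h}\to\Sp_{2g}$$
over $\Q$. In the coordinates on $\HH_g$ given by the new basis, the
holomorphic embedding
\begin{equation}\label{emb}
\HH_1\times\HH_h\to\HH_g,\qquad(\tau,\tau')\mapsto
\begin{pmatrix}\tau\cdot 1_r&0\\0&\tau'\end{pmatrix}
\end{equation}
is equivariant for $\iota$. For sufficiently divisible $N$, the image of
$\Sp_2(\Z,N)\times\Sp_{2h}(\Z,N)$ lies in $\Sp_{2g}(\Z,n)$.

A holomorphic embedding of symmetric domains which is equivariant for a
homomorphism over $\Q$ extends continuously to the rational boundary
components, and induces a morphism of Satake compactifications
(\cite{Sa}, \cite{KK}). We obtain a morphism of projective varieties
$$\mu:X(N)\times A_{h,N}^*\to S^*,$$
where $X(N)=A_{1,N}^*$ is the modular curve. As $\tau\to i\infty$, the
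matrix in (\ref{emb}) tends to the point $\tau'$ of the boundary
component attached to $U$. The element of $\Sp_2(\Q)$ acting by
$\tau\mapsto-1/\tau$ exchanges $U$ and $U'$. Hence
$$\mu(\{\infty\}\times A_{h,N}^*)=\oZ,\qquad
\mu(\{0\}\times A_{h,N}^*)=\oZ'.$$
Both restrictions of $\mu$ are generically finite, since source and
target have dimension $d_h$.

By the theorem of Manin and Drinfeld (\cite{Ma}, \cite{Dr}), the
difference of two cusps of $X(N)$ is torsion in the Jacobian. So
$[\infty]=[0]$ in $CH_0(X(N))$. Taking the product with $A_{h,N}^*$ and
applying $\mu_*$ gives the proposition.
\end{proof}

\section{Descent for the Chern classes of a semi-abelian scheme}

For a semi-abelian scheme $G$ we write
$\lambda_i(G)=c_i((\Lie G)^\vee)$. We use two extension results over a
noetherian normal base (\cite{FC}, I.2.7 and I.2.9). A homomorphism of
semi-abelian schemes given over a dense open subset extends uniquely.
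The closure of a subtorus of a semi-abelian scheme, given over a dense
open subset, is a subtorus.

\begin{lem}\label{generic}
Let $W$ be a smooth connected projective variety, and let $G_1$, $G_2$
be semi-abelian schemes over $W$, possibly of different dimensions.
Assume that the abelian parts of their geometric generic fibres are
isogenous. Then $\lambda_j(G_1)=\lambda_j(G_2)$ in $CH^j(W)$ for all $j$.
\end{lem}

\begin{proof}
Pullback to a smooth projective variety which is generically finite over
$W$ and surjects onto it is injective on Chow groups. We may thus assume
that the toric parts of the two generic fibres are split over $K=\C(W)$,
and that an isogeny $u$ between the abelian parts is defined over $K$.
Choose an isogeny $u'$ in the other direction and an integer $m>0$ with
$u'u=m$ and $uu'=m$.

The toric parts extend to subtori $T_i\subset G_i$, which are split
since $W$ is normal. So $\Lie T_i$ is a trivial subbundle of $\Lie G_i$,
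and the vector bundle
$$N_i=\Lie G_i/\Lie T_i$$
has the same Chern classes as $\Lie G_i$. The differential of $u$ is an
isomorphism $du:N_{1,K}\to N_{2,K}$.

Let $R$ be the local ring of a point of codimension one of $W$. Over the
discrete valuation ring $R$, the quotient $B_i=G_{i,R}/T_{i,R}$ is a
scheme (\cite{An}, Th\'eor\`eme 4.C). It is semi-abelian, with Lie
algebra $N_{i,R}$. Hence $u$ and $u'$ extend to homomorphisms between
$B_1$ and $B_2$, whose composites are still $m$. As $m$ is invertible in
$R$, the map $du$ extends to an isomorphism $N_{1,R}\to N_{2,R}$. So
$du$ and its inverse are regular in codimension one, and therefore on
all of $W$. Thus $N_1\cong N_2$.
\end{proof}

Let $CH^\bullet_{\rm op}(Y)$ denote the operational Chow ring of $Y$
(\cite{Fu}, Chapter 17), with rational coefficients. It acts on
$CH_\bullet(Y)$, satisfies the projection formula, and equals
$CH^\bullet(Y)$ for smooth $Y$. By a theorem of Kimura (\cite{Ki},
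Theorem 2.3), a proper surjective morphism $q:X\to Y$ gives an exact
sequence
\begin{equation}\label{kimura}
0\to CH^\bullet_{\rm op}(Y)\xrightarrow{q^*}CH^\bullet_{\rm op}(X)
\xrightarrow{p_1^*-p_2^*}CH^\bullet_{\rm op}(X\times_YX).
\end{equation}

\begin{thm}\label{descent}
Let $q:X\to Y$ be a surjective morphism of projective varieties, and let
$G$ be a semi-abelian scheme over $X$. Assume that the abelian parts of
$G_x$ and $G_{x'}$ are isogenous for every geometric point $(x,x')$ of
$X\times_YX$. Then $\lambda_j(G)$ is the pullback of a unique class in
$CH^j_{\rm op}(Y)$.
\end{thm}

\begin{proof}
Let $W$ be the disjoint union of projective resolutions of the
irreducible components of $X\times_YX$. By Lemma \ref{generic}, the
class $p_1^*\lambda_j(G)-p_2^*\lambda_j(G)$ vanishes on $W$. The map
$W\to X\times_YX$ is proper and surjective, so by the injectivity in
(\ref{kimura}) this class vanishes on $X\times_YX$. Now apply
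(\ref{kimura}) to $q$.
\end{proof}

By Theorem \ref{known}, 4., this applies to $q:\oS\to S^*$. We denote
the resulting classes on $S^*$ by $\lambda_j$ again. Let $S_h^*$ be the
union of the strata of genus at most $h$. It is closed of dimension
$d_h$. We set
$$D_h=q^{-1}(S_h^*),\qquad
F_h={\rm Im}\big(CH_\bullet(D_h)\to CH_\bullet(\oS)\big).$$

\begin{lem}\label{restr}
Let $V\subset\oS$ be an irreducible closed subvariety whose generic
point maps to a stratum $Z\cong A_{h,n}$. There are a smooth connected
projective variety $W$, a generically finite surjection $f:W\to V$ and a
morphism $\varphi:W\to\overline{A}_{h,n}$ such that
\begin{itemize}
\item[1.] $\varphi=q\circ f$ on $W^\circ=(q\circ f)^{-1}(Z)$;
\item[2.] $f^*\lambda_j=\varphi^*\lambda_j(G')$ for all $j$, where $G'$
is the semi-abelian scheme of dimension $h$ over $\overline{A}_{h,n}$.
\end{itemize}
In particular $f^*\lambda_j=0$ for $j>h$.
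\end{lem}

\begin{proof}
Take for $W$ a resolution of the graph of the rational map from $V$ to
$\overline{A}_{h,n}$ defined by $q$. The two morphisms in 1. agree on a
dense open subset of $W^\circ$, hence on $W^\circ$. By Theorem
\ref{known}, 4., the geometric generic fibre of $\varphi^*G'$ is the
abelian part of that of $f^*G$. So 2. follows from Lemma \ref{generic}.
\end{proof}

\begin{cor}\label{support}
One has:
\begin{itemize}
\item[1.] $\lambda_j\cdot F_h=0$ for $j>h$.
\item[2.] $\lambda_h\cdot F_h\subset F_{h-1}$ for $h\ge1$.
\item[3.] $\Lambda_h\in F_h$.
\item[4.] $\deg(\lambda_1\cdots\lambda_h\cap[\oZ])=v_h$ for every
stratum $Z$ of genus $h$.
\end{itemize}
\end{cor}

\begin{proof}
The space $F_h$ is spanned by classes $[V]$, where the generic point of
$V$ maps to a stratum $Z$ of genus at most $h$. In the notation of Lemma
\ref{restr},
$$\deg(f)\cdot\lambda_j\cap[V]=f_*(f^*\lambda_j\cap[W]).$$
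This gives 1.

For 2. we may assume that $Z$ has genus $h$, since otherwise
$V\subset D_{h-1}$. The morphism $\varphi$ sends $W^\circ$ to $A_{h,n}$.
By Theorem \ref{known}, 5., in genus $h$, the class $f^*\lambda_h$
vanishes on $W^\circ$. It is therefore represented by a cycle on
$W\setminus W^\circ$. This set is mapped by $f$ into
$q^{-1}(\oZ\setminus Z)\subset D_{h-1}$.

Statement 3. follows from 2. by descending induction, starting from
$\Lambda_g=[\oS]\in F_g$.

For 4., choose $V\subset q^{-1}(\oZ)$ mapping generically finitely onto
$\oZ$. The maps $q\circ f:W\to\oZ$ and
$\varphi:W\to\overline{A}_{h,n}$ have the same degree $m$, and
$$m\cdot\deg(\lambda_1\cdots\lambda_h\cap[\oZ])
=\deg\varphi^*\big(\lambda_1(G')\cdots\lambda_h(G')\big)=m\cdot v_h$$
by Theorem \ref{known}, 7., in genus $h$.
\end{proof}

\section{The classes of the strata}

We first treat level $n\ge3$, and then pass to level one.

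\begin{thm}\label{level}
For every stratum $Z\subset A_{g,n}^*$ of genus $h$ one has
$$q_*(\lambda_{h+1}\cdots\lambda_g)=\frac{v_g}{v_h}\,[\oZ]
\in CH_{d_h}(A_{g,n}^*).$$
In particular, the class $[\oZ]$ depends only on $h$.
\end{thm}

\begin{proof}
By Proposition \ref{MD}, the classes of the closures of the strata of
genus $h$ are proportional. By Corollary \ref{support}, 4., the class
$\lambda_1\cdots\lambda_h$ has the same non-zero degree on all of them.
So they are equal.

By Corollary \ref{support}, 3., the class $q_*\Lambda_h$ is represented
by a cycle of dimension $d_h$ on $S_h^*$. The only subvarieties of
$S_h^*$ of this dimension are the closures of the strata of genus $h$.
Hence $q_*\Lambda_h=c\,[\oZ]$ for some $c\in\Q$. Apply the operational
class $\lambda_1\cdots\lambda_h$ and take degrees. The projection
formula, Theorem \ref{known}, 7., and Corollary \ref{support}, 4., give
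$v_g=c\,v_h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Both sides are defined over $\Q$, and extension of the ground field is
injective on Chow groups with rational coefficients. So we may take
$k=\C$.

The left hand side does not depend on the toroidal compactification
(\cite{EG}, Proposition 3.1). We may thus assume that $S\to\sA_g$
extends to a morphism $\oS\to\tilde{\sA}_g$, which has degree
$|\Sp_{2g}(\Z/n)|$. Let $\pi:S^*\to A_g^*$ be the natural map, and let
$Z\subset S^*$ be a stratum of genus $h$. By the projection formula,
Theorem \ref{level} and (\ref{vol}), the left hand side equals
$$\frac{1}{|\Sp_{2g}(\Z/n)|}\cdot\frac{v_g}{v_h}\,\pi_*[\oZ]
=\Big(\prod_{j=h+1}^g|\zeta(1-2j)|\Big)\cdot
\frac{\pi_*[\oZ]}{2^{g-h}\,|\Sp_{2h}(\Z/n)|}.$$
The map $Z=A_{h,n}\to A_h$ has degree $\frac12|\Sp_{2h}(\Z/n)|$ for
$h\ge1$, and degree $1$ for $h=0$. In both cases the last fraction is
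$[A_h^*]_\Q$.
\end{proof}

\begin{thm}\label{partial}
For $0\le r<g$, let $\oS_{\le r}\subset\oS$ be the open set where $G$
has toric rank at most $r$. The kernel of each of the maps
$$R_g\to CH^\bullet(\oS_{\le r}),\qquad
R_g\to H^{2\bullet}(\oS_{\le r})$$
is the ideal generated by $\lambda_{g-r}\cdots\lambda_g$. The image of
the first map has dimension $2^g-2^{g-r-1}$, and it is a direct summand
of the $R_g$-module $CH^\bullet(\oS_{\le r})$.
\end{thm}

\begin{proof}
Put $h=g-r-1$. Then $\oS_{\le r}=\oS\setminus D_h$, and
$$CH^\bullet(\oS_{\le r})=CH^\bullet(\oS)/F_h.$$
By Corollary \ref{support}, 3., both kernels contain $\Lambda_h$.

Conversely, let $a\in R_g$ vanish in $H^\bullet(\oS_{\le r})$. Apply
Lemma \ref{restr} to the irreducible components of $D_h$, obtaining
morphisms $f_i:W_i\to\oS$ whose images cover $D_h$. By \cite{De}, 8.2.7
and 8.2.8, the kernel of $H^\bullet(\oS)\to H^\bullet(\oS_{\le r})$ is
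the sum of the images of the Gysin maps $f_{i*}$. Since
$f_i^*\lambda_j=0$ for $j>h$, the projection formula gives $\deg(ab)=0$
for all $b\in I_h$. By (\ref{pairing}) and Lemma \ref{ann}, one has
$a\in(\Lambda_h)$. This determines both kernels, and the dimension.

For the last assertion we use the tautological projection of
\cite{CMOP}. By (\ref{pairing}), there is a unique map
$t:CH^\bullet(\oS)\to R_g$ with
$$\deg(t(\alpha)\,b)=\deg(\alpha\,b)\quad\text{for all }b\in R_g .$$
It is $R_g$-linear and restricts to the identity on $R_g$. Corollary
\ref{support}, 1., and Lemma \ref{ann} give
$t(F_h)\subset I_h^\perp=(\Lambda_h)$. So $t$ induces a retraction of
$CH^\bullet(\oS_{\le r})$ onto $R_g/(\Lambda_h)$.
\end{proof}

\end{document}
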